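\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\1}{\mathbf 1}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Existence and boundedness of the density of states\\ for attractive Poisson potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger operator on $\R^d$ whose potential is a sum of identical wells centred at the points of a Poisson process. The well is smooth, compactly supported and monotone near the edge of its support; its shape is otherwise arbitrary. We prove that the integrated density of states is absolutely continuous, at all energies and all intensities, and that it is locally Lipschitz when $d\ge2$. The second assertion fails for $d=1$. The main step is to build, out of finitely many wells, a harmonic trap with a large spectral gap. In its presence, a suitable displacement of the impurities acts on solutions as a positive perturbation. The results extend to single-site potentials which change sign.
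\end{abstract}

\section{Introduction}

An electron moving among identical attractive impurities in an amorphous medium is described by the operator
\[ H_\om=-\Delta+\sum_{x\in\om}u(\cdot-x),\qquad u\le0, \]
where $\om$ is a Poisson process on $\R^d$. This operator is almost surely unbounded from below. Its integrated density of states $\cN(E)$ counts the states of energy at most $E$ per unit volume. The existence of $\cN$ and its behaviour at $-\infty$ are classical (cf.\ \cite{PF}, \cite{KP}). We ask whether the density of states $d\cN/dE$ exists and is locally bounded.

For lattice and alloy-type models whose coupling constants have a bounded density, this follows from Wegner's estimate \cite{W}, \cite{CHK}. For Poisson potentials only the positions are random, and the results we know of in dimension $d\ge2$ are of three kinds. a) Estimates of Wegner type hold if the model is modified by giving each impurity a random coupling constant \cite{CH}. b) Tip \cite{T} proved that $\cN$ is absolutely continuous at high energies for a class of repulsive potentials. This is the only result on the existence of the density of states which the survey \cite[\S4.2]{LMW} records for Poisson potentials. c) Following Bourgain and Kenig \cite{BKe}, Germinet, Hislop and Klein proved localization at low energies for repulsive \cite{GHK1} and for attractive \cite{GHK2} impurities. This type of multiscale analysis gives a logarithmic modulus of continuity for $\cN$ in the region where it applies \cite{GK}. Bourgain and Klein \cite{BKl} obtained a logarithmic modulus at all energies for bounded potentials and $d\le3$. For attractive impurities and $d\ge2$, absolute continuity does not seem to have been known on any energy interval.

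Let us describe the difficulty on a simple eigenvalue, with normalized eigenfunction $\psi$. If the impurities $x_1,\dots,x_n$ move with velocities $-v_1,\dots,-v_n$, the eigenvalue moves with velocity
\[ \int W|\psi|^2,\qquad W=\sum_i v_i\cdot\nabla u(\cdot-x_i). \]
We would like this to be positive, but $\int W=0$. The negative part of $W$ has therefore to lie in a region where $\psi$ is small. A potential barrier would provide such a region, but no barrier can be built from wells. We use a spectral gap instead, and proceed as follows.
\begin{enumerate}
\item We add to the configuration a large cloud of wells whose total potential is close to $-k^2(1-|y|^2/R^2)$ on a ball. The levels of this harmonic oscillator are $2k/R$ apart, and $k$ is chosen so that the energies under study lie in the middle of a gap.
\item We add a few more wells and differentiate with respect to their positions. Because of the gap, their velocities can be chosen so that, for a large ball $B$ and \emph{every} $\psi$,
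\begin{equation}\label{intro}
c\int_{|y|<1}|\psi|^2\le\int W|\psi|^2+C\int_B|(H-E)\psi|^2 .
\end{equation}
\item We integrate over the positions of the added wells, which brings us back to the Poisson law. The configurations of steps 1 and 2 occur with positive density, and unique continuation carries the resulting estimate to the rest of the space.
\end{enumerate}
For instance (see Theorems \ref{ac} and \ref{wegner} and \S\ref{examples}):

\medskip
{\it Let $u\le0$ be a nonzero radial function of class $C^2$ with compact support, monotone near the outer boundary of its support. Then, for every intensity, $\cN$ is absolutely continuous on bounded intervals. If $d\ge2$, it is locally Lipschitz on $\R$.}
\medskip

Several of the tools are borrowed. To add particles, differentiate with respect to them and then integrate them back is the lent particle procedure of Bouleau and Denis \cite{BD1}, \cite{BD2}; we need it only for finitely many particles. Displacements of impurities were used to prove a Wegner estimate at the bottom of the spectrum of the random displacement model in \cite{KLNS}. Averaging by means of a commutator in the random parameter is due to Howland \cite{Ho}. Unique continuation is used for related purposes in \cite{CHK} and \cite{BKe}.

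The hypotheses are given in \S2.1. Inequality \eqref{intro} is proved in \S\S2.3--2.4 and averaged in \S2.5. Unique continuation is the subject of \S2.6, and the two main theorems are obtained in \S2.7. In Section 3 we give examples, show that the Lipschitz property fails in dimension one, and remove the sign condition on $u$.

\section{Hypotheses and main estimates.}

\subsection{The operator.}

We write $B_r(z)$ for the open ball of $\R^d$, and $B_r=B_r(0)$. The single-site potential $u:\R^d\to\R$ satisfies the following conditions.

\medskip
\noindent\underline{Hypothesis (H1)}: $u$ is of class $C^1$, it vanishes outside $B_1$, and $\nabla u$ is H\"older continuous of some order $\beta\in(0,1]$.

\smallskip
\noindent\underline{Hypothesis (H2)}: For every unit vector $e$ there are $v\in\R^d$ and $s\in\R$ such that, on the half-space $\{y\cdot e>s\}$, the function $v\cdot\nabla u$ is nonnegative and not identically zero.

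\smallskip
\noindent\underline{Hypothesis (H3)}: $u\le0$.
\medskip

The radius $1$ in (H1) is a choice of the unit of length. Hypothesis (H2) asks that, in each direction, $u$ be monotone on some cap of its support, however thin.

We fix a bounded real background potential $V_0$. For a locally finite configuration $\om$, with $\om(A)$ points in the set $A$, we put
\[ V=V_\om=\sum_{x\in\om}u(\cdot-x),\qquad H_\om=-\Delta+V_0+V_\om . \]
We only consider configurations such that $\om(B_1(y))=O(1+|y|)$. This property is preserved by finite modifications, and it holds almost surely under the law $\bbP$ of the Poisson process of intensity $\lambda>0$. By the Faris--Lavine theorem \cite[Theorem X.38]{RS}, $H_\om$ is then essentially self-adjoint on $C_c^\infty(\R^d)$. Its domain is contained in $H^2_{loc}$.

We fix $E_0>0$ and set $K=E_0+\|V_0\|_\infty$. The letters $c,C$ denote positive constants which may change from line to line. They may depend on $d,u,\lambda,K$, but on $V_0$ only through $K$.

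\subsection{Local mass of a spectral projection.}

Let $S\subset[-E_0,E_0]$ be a Borel set, $P=\1_S(H_\om)$, and $(\psi_j)$ an orthonormal basis of the range of $P$. For bounded $A\subset\R^d$ we put
\[ M(A)=M_{\om,S}(A)=\tr(\1_AP\1_A)=\sum_j\int_A|\psi_j|^2 . \]
When $V_0$ is zero or periodic, with cell $A_0$, the integrated density of states is the distribution function of the measure $S\mapsto|A_0|^{-1}\E M_{\om,S}(A_0)$, cf.\ \cite{PF}.

If $\psi$ is in the range of $P$, so is $H_\om\psi$, and $\|H_\om\psi\|\le E_0\|\psi\|$. A finite number of applications of the interior $W^{2,p}$ estimate and of the Sobolev embedding therefore gives $\sup_{B_1(y)}|\psi|\le C(1+\om(B_3(y)))^C\|\psi\|$. This bounds $\sum_j|\psi_j|^2$ on $B_1(y)$. Hence $M$ is finite, and
\begin{equation}\label{finite}
\sup_y\E M(B_1(y))<\infty .
\end{equation}
Let $g$ be bounded with compact support. Since $(\Delta-V)\psi_j=V_0\psi_j-H_\om\psi_j$ and the Hilbert--Schmidt norms satisfy $\|gH_\om P\|_{HS}\le E_0\|gP\|_{HS}$, we have
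\begin{equation}\label{HS}
\sum_j\|g(\Delta-V)\psi_j\|^2\le K^2\sum_j\|g\psi_j\|^2 .
\end{equation}
For real $g\in C_c^2$ and $\psi\in H^2_{loc}$, integration by parts gives
\begin{equation}\label{ipp}
\int g|\nabla\psi|^2=\frac12\int\Delta g\,|\psi|^2-\re\int g\bar\psi\Delta\psi .
\end{equation}
From \eqref{HS} and \eqref{ipp}, if $A'$ contains the $\frac12$-neighbourhood of $A$, then
\begin{equation}\label{cacc}
\sum_j\int_A|\nabla\psi_j|^2\le C\big(1+\sup_{A'}|V|\big)M(A').
\end{equation}

\subsection{Displacements of finitely many particles.}

For $x,v\in(\R^d)^n$ we set
\[ V_x=\sum_{i=1}^nu(\cdot-x_i),\qquad W_{x,v}=\frac d{dt}\Big|_{t=0}V_{x-tv}=\sum_{i=1}^nv_i\cdot\nabla u(\cdot-x_i). \]
A real function $\Phi\in C_c(\R^d)$ is called \emph{attainable} if there are $n$, $v$ and a nonempty open set $O\subset(\R^d)^n$ such that $W_{x,v}\ge\Phi$ on $\R^d$ for all $x\in O$. Sums and positive multiples of attainable functions are attainable. The next lemma is the only place where (H2) is needed.

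\begin{Le}\label{shell}
There is $b\ge2$ such that, for every $L>b$, some attainable function $\Phi_L$ is nonnegative on $\{|y|\ge b\}$ and positive on $\{b\le|y|\le L\}$.
\end{Le}

\begin{proof}
Given a unit vector $e$, take $v,s$ from (H2) and put $w=v\cdot\nabla u$. Choose $p$ and $\delta_e\in(0,1]$ with $w(p)>0$ and $p\cdot e\ge s+3\delta_e$. If $w(p+h)<0$, then $|h|\le2$ and $h\cdot e\le-3\delta_e$. Thus $h\cdot e'\le-2\delta_e$ whenever $|e'-e|<\delta_e/2$. Cover the unit sphere by finitely many of these neighbourhoods. Let $\delta$ be the smallest of the corresponding $\delta_e$, and let $b=2/\delta$.

Let $|a|\ge b$, and take $w,p$ associated with a neighbourhood containing $a/|a|$. The function $w(\cdot-a+p)$ is positive at $a$. If it is negative at $a+h$, then
\[ |a+h|^2\le|a|^2-4\delta|a|+4\le(|a|-\delta)^2 . \]
For small $\eps<\delta/2$, the function $\Phi^a(y)=\min_{|h|\le\eps}w(y-a+p-h)$ is therefore attainable, positive at $a$, and nonnegative for $|y|\ge|a|-\delta/2$.

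Let $A_j=\{b+j\delta/2\le|y|\le b+(j+1)\delta/2\}$, $j\ge0$. By compactness, a finite sum $\Psi_j$ of functions $\Phi^a$, $a\in A_j$, is positive on $A_j$. It is nonnegative for $|y|\ge b+j\delta/2$. We take for $\Phi_L$ a finite sum $\sum_j\eps_j\Psi_j$, choosing each $\eps_j>0$ in turn so small that the partial sum remains positive on the compact set $A_0\cup\dots\cup A_{j-1}$.
\end{proof}

\begin{Le}\label{approx}
Let $g\in C_c^\infty(\R^d)$ be real with $\int g=0$, and let $\Phi\in C_c(\R^d)$. If $\Phi\le u*g$ on $\R^d$ and $\Phi<u*g$ on $\bar B_b$, then $\Phi$ is attainable.
\end{Le}

\begin{proof}
Write $g=\operatorname{div}X$ with $X$ smooth and supported in $B_{L-2}$, for some $L>b$. Then $u*g=\int X(x)\cdot\nabla u(\cdot-x)\,dx$. For small $\tau>0$, the function $u*g-\Phi+\tau\Phi_L$ is at least some $\eps>0$ on $\bar B_L$. A Riemann sum provides $v$ and a nonempty open set $O\subset(B_{L-1})^n$ on which $\|W_{x,v}-u*g\|_\infty\le\eps$. Thus $W_{x,v}\ge\Phi-\tau\Phi_L$ on $\bar B_L$. The same holds outside $B_L$, where $W_{x,v}=u*g=0$ and $\Phi_L\ge0$. So $\Phi-\tau\Phi_L$ is attainable, and hence so is $\Phi$.
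\end{proof}

\subsection{A harmonic trap made of impurities.}

We first choose a cutoff. Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. For small $\eps>0$ put
\[ \chi(y)=\zeta\Big(\frac{\log(1-|y|^2)}{\log\eps}\Big)\1_{B_1}(y),\qquad Q=48(1-|y|^2)|\nabla\chi|^2-\chi^2 . \]
These functions are smooth and supported in $\bar B_\theta$, where $\theta=\sqrt{1-\eps}$. As $\eps\to0$ we have $\int\chi^2\to|B_1|$, while
\[ \int(1-|y|^2)|\nabla\chi|^2\le\frac C{|\log\eps|^2}\int_{B_\theta}\frac{dy}{1-|y|^2}\le\frac C{|\log\eps|}. \]
We fix $\eps$ once and for all so that
\begin{equation}\label{Qneg}
\int Q<0 .
\end{equation}
For $R>0$ we write $D=\bar B_{\theta R}$ and $p(y)=1-|y|^2/R^2$. In spite of \eqref{Qneg}, the weight $Q(\cdot/R)$ is almost nonnegative on solutions in a trap.

\begin{Le}\label{trap}
Let $k\ge1$ be such that $kR-d$ is an odd integer. Let $q$ be a real function with $|q+k^2p|\le k/(2R)$ on $D$. Then, for $\psi\in H^2_{loc}$ and $f=(-\Delta+q)\psi$,
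\[ \int Q(y/R)|\psi(y)|^2dy\ge-\frac{C_R}k\int_D\big(|\psi|^2+|f|^2\big), \]
where $C_R$ does not depend on $k$, $q$, $\psi$.
\end{Le}

\begin{proof}
The spectrum of $-\Delta-k^2p=-\Delta+(k/R)^2|y|^2-k^2$ on $L^2(\R^d)$ consists of the numbers $(k/R)(2j+d-kR)$, $j\ge0$. They are odd multiples of $k/R$. Hence $\|(-\Delta+q)\varphi\|\ge\frac k{2R}\|\varphi\|$ for every $\varphi\in H^2$ supported in $D$. Take $\varphi=\chi_R\psi$ with $\chi_R=\chi(\cdot/R)$, and put $g=|\nabla\chi_R|^2$. We get
\[ \frac{k^2}{4R^2}\|\chi_R\psi\|^2\le3\|\chi_Rf\|^2+12\int g|\nabla\psi|^2+3\|\psi\Delta\chi_R\|^2 . \]
Since $\Delta\psi=q\psi-f$, identity \eqref{ipp} gives
\[ \int g|\nabla\psi|^2\le k^2\int gp|\psi|^2+C_Rk\int_D\big(|\psi|^2+|f|^2\big). \]
It remains to multiply by $4R^2/k^2$ and to note that $48R^2gp-\chi_R^2=Q(\cdot/R)$.
\end{proof}

The trap requires about $k^2$ wells, and an error small compared with $k$. Independent identically distributed positions would give an error of order $k$. We use stratified sampling, as in discrepancy theory \cite{BC}.

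\begin{Le}\label{cloud}
Assume $\int u<0$ and fix $R$ large enough. For every $k$ there is a finite family $x'$ of points such that $\sup_D|V_{x'}+k^2p|=o(k)$ as $k\to\infty$.
\end{Le}

\begin{proof}
Put $u_0=\int u$, $\mu_1=u_0^{-1}\int y\,u(y)dy$, $\mu_2=u_0^{-1}\int|y|^2u(y)dy$ and
\[ \sigma(x)=\frac{R^2+\mu_2-|\mu_1|^2-|x+\mu_1|^2}{|u_0|R^2}\,\1_{B_{\theta R+1}}(x). \]
Expanding the square shows that $u*\sigma=-p$ on $D$. As $\theta<1$, we have $\sigma\ge0$ for large $R$.

Divide $\R^d$ into cubes of side $h=1/\log k$. In each cube $A$ place $\lfloor k^2\int_A\sigma\rfloor$ points with density proportional to $\1_A\sigma$, all points being independent. For $y\in D$, the mean of $V_{x'}(y)$ differs from $-k^2p(y)$ by $O(h^{-d})$, because of the integer parts. Moreover $V_{x'}(y)$ is a sum of $O(k^2)$ independent variables, each ranging over an interval of length $O(h)$. By Hoeffding's inequality, it deviates from its mean by more than $k(\log k)^{-1/4}$ with probability at most $2\exp(-c(\log k)^{3/2})$. For large $k$, some realization thus has no such deviation at any of the $O(k^{2d})$ points of a $k^{-2}$-net of $D$. The Lipschitz constant of $V_{x'}+k^2p$ on $D$ is $O(k^2)$, and the lemma follows.
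\end{proof}

\begin{Pro}\label{positive}
There are $\ell\ge2$, $n\ge1$, $v\in(\R^d)^n$ and a nonempty open set $O\subset(B_{\ell-1})^n$ such that
\begin{equation}\label{pos}
c\int_{B_1}|\psi|^2\le\int W_{x,v}|\psi|^2+C\int_{B_\ell}|(-\Delta+U+V_x)\psi|^2
\end{equation}
for all $x\in O$, all real $U$ with $\|U\|_\infty\le K$, and all $\psi\in H^2_{loc}$.
\end{Pro}

\begin{proof}
Take a nonnegative $\varphi\in C_c^\infty$ equal to $1$ on $B_1$. By \eqref{Qneg} there is $c_0>0$ such that $G=Q+c_0\varphi$ has integral zero. Let $g=G(\cdot/R)/\int u$. By (H3), $u*g$ is the convolution of $G(\cdot/R)$ with a fixed compactly supported probability density. Also $G\ge0$ outside $B_\theta$. For large $R$ we therefore have
\[ u*g\ge Q(\cdot/R)+c_0/2\ \text{ on }B_R,\qquad u*g\ge0\ \text{ outside }B_R . \]
Fix such an $R$, with $\theta R>b$ and large enough for Lemma \ref{cloud}. Let $\xi$ be continuous with $\1_D\le\xi\le\1_{B_R}$. By Lemma \ref{approx}, $Q(\cdot/R)+c_0\xi/4$ is attainable. This gives a first family of particles, with positions in a bounded open set and with fixed velocities, for which
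\[ W\ge Q(\cdot/R)+\tfrac{c_0}4\1_D . \]
The potential of this family is bounded, and $k$ has not yet been chosen.

We now adjoin the family $x'$ of Lemma \ref{cloud}, with velocities zero, so that $W$ is unchanged. Take $k$ large with $kR-d$ an odd integer. Then $C_R/k\le c_0/8$, and $q=U+V_x$ satisfies $|q+k^2p|\le k/(4R)$ on $D$. The bound $k/(2R)$ persists when $x'$ varies in a small open set. Lemma \ref{trap} gives \eqref{pos} with $c=c_0/8$, for any sufficiently large $\ell$.
\end{proof}

\subsection{Averaging over the positions of the added particles.}

We write $\om+x$ for the configuration obtained by adding the points $x_1,\dots,x_n$ to $\om$.

\begin{Pro}\label{average}
There are a nonempty open set $O_1\subset O$ and $\gamma>0$ with the following property. If $\om$ has no point in $B_{\ell+1}$, if $I\subset[-E_0,E_0]$ is an interval and if $0<\eta\le1$, then
\[ \int_{O_1}M_{\om+x,I}(B_1)\,dx\le C\eta^{-\gamma}|I|+\eta\int_OM_{\om+x,I}(B_\ell)\,dx . \]
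\end{Pro}

\begin{proof}
Choose $O_1$ and $\tau_0\in(0,1]$ with $O_1+[-\tau_0,\tau_0]v\subset O$. Let $0<\tau\le\tau_0$, $x\in O_1+[0,\tau]v$ and $E\in I$. For $0\le t\le\tau$, denote by $H_t$, $P_t=\1_I(H_t)$ and $M_t$ the objects associated with $\om+(x-tv)$. Put $m=\int_0^\tau M_t(B_\ell)\,dt$.

Let $f$ be a unit vector of $L^2(B_1)$, extended by zero, and set
\[ \psi_t=P_tf,\qquad g_t=(H_t-E)\psi_t,\qquad\Psi=\int_0^\tau\psi_t\,dt,\qquad a=\int_0^\tau\|\psi_t\|^2dt . \]
Then $\|g_t\|\le|I|\,\|\psi_t\|$ and $a=\langle f,\Psi\rangle\le\|\1_{B_1}\Psi\|$. Since $\|\1_{B_\ell}\psi_t\|^2\le M_t(B_\ell)\|\psi_t\|^2$, we also have
\begin{equation}\label{ma}
\Big(\int_0^\tau\|\1_{B_\ell}\psi_t\|\,dt\Big)^2\le ma .
\end{equation}
The operators $H_t$ have a common domain, so for $t\ne t'$
\[ \Big\langle\psi_t,\frac{H_t-H_{t'}}{t-t'}\psi_{t'}\Big\rangle=\frac{\langle g_t,\psi_{t'}\rangle-\langle\psi_t,g_{t'}\rangle}{t-t'} . \]
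Integrate over $\{|t-t'|>\eps\}\subset[0,\tau]^2$. The truncated Hilbert transforms are Fourier multipliers bounded uniformly in $\eps$, so they are uniformly bounded on $L^2$ functions with values in a Hilbert space. The integral of the right side is thus at most $C|I|a$ in modulus. By (H1), the quotient on the left is multiplication by a function which differs from $W_{x,v}$ by at most $C\tau^\beta\1_{B_\ell}$. Letting $\eps\to0$ and using \eqref{ma},
\[ \langle\Psi,W_{x,v}\Psi\rangle\le C(|I|+\tau^\beta m)\,a . \]
Next, $(H_0-E)\psi_t=g_t-(H_t-H_0)\psi_t$ and $|H_t-H_0|\le C\tau\1_{B_\ell}$, so that
\[ \|(H_0-E)\Psi\|^2\le C(|I|^2+\tau^2m)\,a . \]
On $B_\ell$ we have $H_0-E=-\Delta+U+V_x$ with $U=V_0-E$. Applying \eqref{pos} to $\Psi$ gives $a^2\le C(|I|+\tau^\beta m)a$, that is,
\begin{equation}\label{vector}
\int_0^\tau\langle f,P_tf\rangle\,dt\le C(|I|+\tau^\beta m).
\end{equation}

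To pass to the trace, let $f_1,\dots,f_J$ be the first $J$ Neumann eigenfunctions of $B_1$. By Weyl's bound on the next eigenvalue,
\[ \int_{B_1}|\psi|^2\le\sum_{i\le J}|\langle f_i,\psi\rangle|^2+CJ^{-2/d}\int_{B_1}|\nabla\psi|^2 . \]
Sum this over an orthonormal basis of the range of $P_t$. The potential is bounded by a constant on $B_\ell$, so \eqref{cacc} and \eqref{vector} give
\[ \int_0^\tau M_t(B_1)\,dt\le CJ|I|+C\big(J\tau^\beta+J^{-2/d}\big)m . \]
The coefficient of $m$ is at most $\eta$ for suitable $J$ of order $\eta^{-d/2}$ and $\tau$ of order $\eta^{(1+d/2)/\beta}$. Finally, integrate over $x\in O_1+[0,\tau]v$ and divide by $\tau$. For each $t$, the point $x-tv$ ranges over a set which contains $O_1$ and is contained in $O$. This gives the result, with $\gamma=d/2+(1+d/2)/\beta$.
\end{proof}

We say that $z\in\R^d$ is \emph{good} for $\om$ if the points of $\om$ in $B_{\ell+1}(z)$ are exactly $z+x_1,\dots,z+x_n$ for some $x\in O_1$. The points of the lattice $Z=2(\ell+1)\mathbb Z^d$ are good independently, with the same positive probability.

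Put $\kappa=\lambda^ne^{-\lambda|B_{\ell+1}|}$. For a nonnegative function $F$ of the configuration in $B_{\ell+1}$ we have
\[ \E[\1_{\{0\text{ good}\}}F]\le\kappa\int_{O_1}F(x)\,dx,\qquad\kappa\int_OF(x)\,dx\le n!\,\E F . \]
Condition on the configuration outside $B_{\ell+1}(z)$, and apply Proposition \ref{average} with $\eta/n!$ and a translate of $V_0$. For $S=I$ and every event $A$ determined by $\om$ outside $B_{\ell+1}(z)$, we obtain
\begin{equation}\label{good}
\E\big[\1_A\1_{\{z\text{ good}\}}M(B_1(z))\big]\le C\eta^{-\gamma}|I|\,\bbP(A)+\eta\,\E M(B_\ell(z)).
\end{equation}

\subsection{Unique continuation from the good points.}

In this subsection $S$ is any Borel subset of $[-E_0,E_0]$, and no constant depends on it. A ball of radius $r$ contains no good point with probability of order $e^{-cr^d}$. We must therefore cross such a ball at a cost $e^{o(r^d)}$. Estimates in terms of $\sup|V|$, as in \cite{BKe}, are too expensive for this in low dimensions. We use instead
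\[ T(z,r)=\int_0^{10r}\sup_{|y-z|=\rho}\big(|V(y)|+|\nabla V(y)|\big)\,d\rho , \]
together with a radial energy method in the manner of \cite{CV}, \cite{Da}.

\begin{Le}\label{three}
There is $C_0$ such that, if $1\le s\le r/4$ and $\alpha\ge C_0r\,(r+T(z,r))^{1/2}$, then
\[ M(B_r(z))\le(r/s)^{9\alpha}M(B_s(z))+e^{-\alpha}M(B_{10r}(z)). \]
\end{Le}

\begin{proof}
Take $z=0$, $T=T(0,r)$, and write $y=e^t\vartheta$ with $|\vartheta|=1$ and $t\in[t_0,t_1]=[\log(s/4),\log(9r)]$. Put
\[ b_1(t)=\sup_\vartheta|\partial_t(e^{2t}V)|,\qquad b_2(t)=1+K^2e^{4t}/\alpha,\qquad a(t)=\alpha^2+\int_t^{t_1}(b_1+2b_2). \]
The last integral is at most $C(r^2T+\log r+r^4/\alpha)$. Thus $\alpha^2\le a\le2\alpha^2$ if $C_0$ is large. Let $Y''=aY$ with $Y(t_0)=1$ and $Y'(t_0)=\alpha$. Since $(Y'/Y)'=a-(Y'/Y)^2$, we have $\alpha\le Y'/Y\le\sqrt2\alpha$.

Let $f$ be smooth with compact support in $\{s/4<|y|<9r\}$, and write $f=e^{-(d-2)t/2}Yh$. Then $e^{2t}(\Delta-V)f=e^{-(d-2)t/2}Y\mathcal Lh$, where
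\[ \mathcal Lh=h''+2\frac{Y'}Yh'+\Big(a-\frac{(d-2)^2}4+\Delta_\vartheta-e^{2t}V\Big)h \]
and $\Delta_\vartheta$ is the Laplacian of the sphere (zero if $d=1$). Integrating by parts with respect to $dt\,d\vartheta$,
\begin{align*}
\re\iint\mathcal Lh\,\bar h'&=2\iint\frac{Y'}Y|h'|^2+\frac12\iint\big(\partial_t(e^{2t}V)-a'\big)|h|^2\\
&\ge2\alpha\iint|h'|^2+\iint b_2|h|^2 .
\end{align*}
As $|\mathcal Lh||h'|\le2\alpha|h'|^2+|\mathcal Lh|^2/(8\alpha)$, we get $8\alpha\iint b_2|h|^2\le\iint|\mathcal Lh|^2$. With the radial weight $w(\rho)=\rho/Y(\log\rho)$ this reads
\begin{equation}\label{carleman}
8\int\big(\alpha|y|^{-4}+K^2\big)w^2|f|^2dy\le\int w^2|(\Delta-V)f|^2dy .
\end{equation}
It extends to $f\in H^2$ with compact support in the annulus. Moreover $-2\alpha\le\rho w'/w\le-\alpha/2$.

Apply \eqref{carleman} to $f=\zeta\psi_j$ and sum over $j$. Here $\zeta$ is a cutoff supported in the annulus, equal to $1$ for $s/2\le|y|\le8r$, whose first and second derivatives are bounded by a constant. By \eqref{HS}, the terms $\zeta(\Delta-V)\psi_j$ are absorbed by the term in $K^2$ on the left. The commutators $[\Delta,\zeta]\psi_j$ are estimated by \eqref{cacc}, noting that $1+\sup_{B_{10r}}|V|\le1+T\le\alpha^2$ by integration along rays. Hence
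\[ w(r)^2M(B_r\setminus B_{s/2})\le C\alpha r^4\big(w(s/4)^2M(B_s)+w(8r)^2M(B_{10r})\big). \]
We have $w(s/4)/w(r)\le(4r/s)^{2\alpha}\le(r/s)^{4\alpha}$ and $w(8r)/w(r)\le8^{-\alpha/2}$. Also $1+C\alpha r^4\le2^\alpha$ if $C_0$ is large. The lemma follows.
\end{proof}

This will be enough for $d\ge3$. In the plane, the factor $\log(r/s)$ in the exponent is too large when $s=1$, and we have to use many good points at once. For $d=2$, call the ball $B_s(z)$ \emph{regular} if it contains at least $c_1s^2$ good points of $Z$, if $\om(B_{10s}(z))\le C_1s^2$, and if
\[ F(y):=\sum_{x\in\om\cap B_{10s}(z)}\log\frac{1+400s^2}{1+|y-x|^2}\le C_1s^2\qquad\text{for all }y\in B_{10s}(z). \]
The weight with many poles used below is of the type introduced by Donnelly and Fefferman \cite{DF}.

\begin{Le}\label{plane}
Let $d=2$. There are $c_1,C_1,C_2>0$ such that, for large $s$, the ball $B_s(z)$ is regular with probability at least $1-e^{-cs^2}$, and in that case
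\[ M(B_s(z))\le e^{C_2s^2}\sum_{z'\in Z\cap B_s(z)\ \mathrm{good}}M(B_1(z'))+e^{-2s^2}M(B_{10s}(z)). \]
\end{Le}

\begin{proof}
The first two conditions follow from the usual large deviation bounds for binomial and Poisson variables. For $y\in B_{10s}(z)$, the exponential formula gives
\[ \E e^{F(y)/2}\le\exp\Big(\lambda\int_{B_{20s}}\Big(\frac{1+400s^2}{1+|x|^2}\Big)^{1/2}dx\Big)\le e^{Cs^2}. \]
Since $|\nabla F|\le\om(B_{10s}(z))$, Markov's inequality at the points of a $1$-net gives the third condition.

Suppose the ball is regular, and move the origin to $z$. Let $z_1,\dots,z_m$ be its good lattice points. With constants $\Lambda\ge8$ and $\Lambda'>0$ to be chosen, put
\[ w=1+\sum_{x\in\om\cap B_{10s}}\frac1{(1+|y-x|^2)^2},\qquad
\phi=\Lambda\big(|y|^2-F\big)+\frac{\Lambda's^2}m\sum_{i=1}^m\log\frac{2s}{|y-z_i|}. \]
Away from the $z_i$ we have $\Delta\phi=4\Lambda w$. Moreover $\Delta\log w\le\Delta w/w\le16\le2\Lambda w$, and $|V|\le4\|u\|_\infty w$ on $B_{9s}$.

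For smooth real $\varphi$ and compactly supported $f$, integration by parts gives the classical inequality $\int|\bar\partial f|^2e^\varphi\ge\frac14\int\Delta\varphi\,|f|^2e^\varphi$, and the same with $\partial$. Since $\Delta=4\bar\partial\partial$, applying it with $\varphi=\phi-\log w$ and then with $\varphi=\phi$ yields
\[ \int|\Delta f|^2w^{-1}e^\phi\ge8\Lambda\int|\partial f|^2e^\phi\ge8\Lambda^2\int|f|^2we^\phi \]
for $f\in H^2$ with compact support avoiding the $z_i$.

Take $f=\zeta\psi_j$, where $\zeta$ vanishes on the balls $B_{1/4}(z_i)$ and outside $B_{9s}$, equals $1$ on $B_{8s}\setminus\bigcup_iB_{1/2}(z_i)$, and has bounded derivatives. By \eqref{HS} and the bound on $|V|$,
\[ \sum_j\int\zeta^2|\Delta\psi_j|^2w^{-1}e^\phi\le C\sum_j\int\zeta^2|\psi_j|^2we^\phi , \]
with $C$ independent of $\Lambda$ and $\Lambda'$. We fix $\Lambda$ so large that this term is absorbed.

The first term of $\phi$ is now bounded in modulus by some $C_3s^2$ on $B_{10s}$. The second is nonnegative on $B_s$, and is at most $-\Lambda's^2$ for $|y|\ge8s$. It is at most $C\Lambda's^2$ on the support of $\zeta$, because $m\ge c_1s^2$ and the sum of $\log^+(2s/|y-z'|)$ over the lattice points $z'$ with $|y-z'|\ge\frac14$ is $O(s^2)$. We estimate the commutators by \eqref{cacc}, using $|V|\le Cs^2$ on $B_{9s+1}$, and obtain
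\[ M\Big(B_s\setminus\bigcup_iB_{1/2}(z_i)\Big)\le Cs^2e^{2C_3s^2}\Big(e^{C\Lambda's^2}\sum_iM(B_1(z_i))+e^{-\Lambda's^2}M(B_{10s})\Big). \]
It remains to take $\Lambda'=2C_3+3$.
\end{proof}

Let $Z_r=\{z\in Z:\ r/4\le|z|\le2r\}$.

\begin{Pro}\label{observe}
Let $d\ge2$. There is $c_*>0$ with the following property. For every $\delta>0$ and all large $r$, there is an event $\Omega_r$, determined by $\om\cap B_{11r}$, such that $\bbP(\Omega_r^c)\le e^{-c_*r^d}$ and, on $\Omega_r$,
\[ M(B_1)\le e^{\delta r^d}\sum_{z\in Z_r}\1_{\{z\ \mathrm{good}\}}M(B_1(z))+e^{-r}M(B_{11r}). \]
\end{Pro}

\begin{proof}
Let $A_r=\{r/2\le|z|\le r-1\}$. For $z\in A_r$ we have $B_1\subset B_r(z)$ and $B_{10r+1}(z)\subset B_{11r}$.

1. Suppose $d\ge3$. Let $\Omega_r$ be the event that some $z\in Z\cap A_r$ is good and that $\om(B_{11r})\le2\lambda|B_{11r}|$. Its complement has probability at most $e^{-cr^d}$. Each particle contributes at most a constant to $T(z,r)$, so $T(z,r)\le Cr^d$ on $\Omega_r$. Apply Lemma \ref{three} at a good $z$, with $s=1$ and $\alpha=Cr^{1+d/2}$. As $\alpha\log r=o(r^d)$, the result follows.

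2. Suppose $d=2$. Fix a small $\eps>0$ and put $s=\eps r$. Choose a set $X\subset A_r$ of at least $c\eps^{-2}$ points at mutual distances at least $20s$. Let $\Omega_r$ be the event that $B_s(z)$ is regular for some $z\in X$, and that $T(z,r)\le\eps^6r^2$ for all $z\in X$. These balls are regular independently, so the first requirement fails with probability at most $e^{-cr^2}$, where $c$ does not depend on $\eps$.

For the second requirement, let $j\in[0,10r]$ be an integer. On $\{j\le|y-z|\le j+1\}$ we have $|V|+|\nabla V|\le C\om(\square_j)$, where $\square_j$ is a most populated unit lattice square among those meeting $\{j-1\le|y-z|\le j+2\}$. A given square occurs for boundedly many $j$. Thus $T(z,r)\le C'\om(A)$ for some union $A$ of at most $11r$ unit lattice squares contained in $B_{12r}$. There are $e^{O(r\log r)}$ such unions. For each of them, with $t=C'\eps^{-6}$,
\[ \bbP\big(C'\om(A)>\eps^6r^2\big)\le e^{-r^2}\E e^{t\om(A)}\le\exp(11\lambda re^t-r^2). \]
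So the second requirement fails with probability at most $e^{-r^2/2}$ for large $r$.

On $\Omega_r$, apply Lemma \ref{three} at the centre $z$ of a regular ball, with $\alpha=2C_0\eps^3r^2$. For small $\eps$ we have $(r/s)^{9\alpha}=\eps^{-9\alpha}\le e^{s^2}$. Lemma \ref{plane} then gives
\[ M(B_1)\le e^{(C_2+1)\eps^2r^2}\sum_{z'\in Z_r}\1_{\{z'\text{ good}\}}M(B_1(z'))+\big(e^{-s^2}+e^{-\alpha}\big)M(B_{11r}). \]
We conclude by taking $\eps$ such that $(C_2+1)\eps^2\le\delta$.
\end{proof}

\subsection{Obtaining the density of states.}

\begin{Th}\label{ac}
Let $d\ge1$, $\lambda>0$, $V_0\in L^\infty$, and assume {\rm(H1)} to {\rm(H3)}. If $S\subset\R$ is a Borel set of Lebesgue measure zero, then $\1_S(H_\om)=0$ almost surely. In particular, if $V_0$ is zero or periodic, the measure $d\cN$ is absolutely continuous.
\end{Th}

\begin{proof}
We may assume $S\subset[-E_0,E_0]$. Cover $S$ by countably many disjoint subintervals of $[-E_0,E_0]$ of total length at most $\eps$. Summing \eqref{good} over them,
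\[ \E\big[\1_{\{z\text{ good}\}}M_{\om,S}(B_1(z))\big]\le C\eta^{-\gamma}\eps+\eta\,\E M_{\om,[-E_0,E_0]}(B_\ell(z)). \]
Let $\eps\to0$ and then $\eta\to0$, using \eqref{finite}. Almost surely, $M_{\om,S}(B_1(z))=0$ at every good $z\in Z$, and such a point exists. Lemma \ref{three}, with $s=1$ and $\alpha\to\infty$, gives $M_{\om,S}(B_r(z))=0$ for all $r\ge4$.
\end{proof}

\begin{Th}\label{wegner}
Under the same hypotheses, let $d\ge2$. For every $E_0>0$ there is a constant $C$, depending only on $d,u,\lambda,E_0$ and $\|V_0\|_\infty$, such that for every interval $I\subset[-E_0,E_0]$
\[ \sup_{y\in\R^d}\E\tr\big(\1_{B_1(y)}\1_I(H_\om)\1_{B_1(y)}\big)\le C|I| . \]
In particular, if $V_0$ is zero or periodic, $\cN$ is locally Lipschitz on $\R$.
\end{Th}

\begin{proof}
Denote the left side by $\mathfrak m$. It is finite by \eqref{finite}. Choose $\delta>0$ with $(1+\gamma)\delta\le\frac12100^{-d}c_*$, and put $r_j=100^jr_0$ with $r_0$ large. Let $A_0$ be the whole probability space, and $A_j=\Omega_{r_{j-1}}^c$ for $j\ge1$. Almost surely some $\Omega_{r_j}$ occurs, and $A_j$ occurs for the first such $j$. By Proposition \ref{observe},
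\[ M(B_1)\le\sum_{j\ge0}\Big(e^{\delta r_j^d}\sum_{z\in Z_{r_j}}\1_{A_j}\1_{\{z\text{ good}\}}M(B_1(z))+e^{-r_j}M(B_{11r_j})\Big). \]
The event $A_j$ is determined by the configuration in the ball of radius $11r_j/100$. This ball does not meet $B_{\ell+1}(z)$ for $z\in Z_{r_j}$. We may therefore apply \eqref{good} with $\eta=e^{-\delta r_j^d-r_j}$, and we get
\[ \E M(B_1)\le C|I|\sum_{j\ge0}r_j^d\,e^{(1+\gamma)\delta r_j^d+\gamma r_j}\,\bbP(A_j)+C\mathfrak m\sum_{j\ge0}r_j^d\,e^{-r_j}, \]
with $C$ independent of $r_0$. Fix $r_0$ so large that the last term is at most $\mathfrak m/2$. The first series converges, since $d\ge2$ and $\bbP(A_j)\le\exp(-100^{-d}c_*r_j^d)$ for $j\ge1$. Thus $\E M(B_1)\le C|I|+\mathfrak m/2$. Translating $V_0$ changes neither $\mathfrak m$ nor the constants, so the same bound holds for every ball $B_1(y)$. Hence $\mathfrak m\le2C|I|$.
\end{proof}

\section{Examples and extensions.}

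\subsection{Admissible wells.}\label{examples}

Let $u$ satisfy (H1). Suppose that there are $0<a'<a\le1$ such that $u(y)=f(|y|)$ for $|y|>a'$, where $f$ is monotone and not constant on $(a',a)$, and zero beyond $a$. Then (H2) holds with $s=a'$ and $v=\pm e$, since $e\cdot\nabla u=f'(|y|)\,e\cdot y/|y|$ on the half-space $\{y\cdot e>a'\}$. No symmetry or monotonicity is required in $B_{a'}$.

This includes the usual radial wells, for instance $-(1-|y|^2)_+^2$ and its positive multiples. Hypothesis (H2) is invariant under affine changes of variables, so ellipsoidal wells are covered too. Finally, any $C^2$ well with compact support satisfies (H2) after the addition of an arbitrarily shallow monotone radial well of larger support.

\subsection{Dimension one.}

The restriction $d\ge2$ in Theorem \ref{wegner} is necessary. The mechanism is well known for point interactions, cf.\ \cite{FL}, \cite{Ha}.

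\begin{Pro}
Let $d=1$, $V_0=0$, and assume {\rm(H1)} to {\rm(H3)}. Let $-\kappa^2<0$ be the lowest eigenvalue of $-d^2/dy^2+u$. If $2\lambda<\kappa$, then $\cN$ is not Lipschitz in any neighbourhood of $-\kappa^2$.
\end{Pro}

\begin{proof}
With probability $\lambda e^{-\lambda(2L+6)}$, the configuration has exactly one point in $[-L-3,L+3]$, and this point lies in $[0,1]$. Take the normalized ground state of the corresponding well and cut it off between $|y|=L+1$ and $|y|=L+2$. We obtain $\psi$ with $\|\psi\|\le1$ and $\|(H_\om+\kappa^2)\psi\|\le C'e^{-\kappa L}$. Moreover $\|\1_{B_R}\psi\|\ge3/4$ for a fixed $R$ and all large $L$.

Let $I$ be the interval of centre $-\kappa^2$ and radius $4C'e^{-\kappa L}$. Then $\|\1_I(H_\om)\psi-\psi\|\le1/4$, so that $M_{\om,I}(B_R)\ge1/4$. By stationarity, the increment of $\cN$ over $I$ is at least $ce^{-2\lambda L}$, which is a constant times $|I|^{2\lambda/\kappa}$.
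\end{proof}

\subsection{Single-site potentials which change sign.}

A well may also have a repulsive core or a repulsive rim. It turns out that either a barrier can be built from such impurities, or the trap can.

\begin{Th}
Theorems \ref{ac} and \ref{wegner} remain true without {\rm(H3)}.
\end{Th}

\begin{proof}
Hypothesis (H3) was used only for Proposition \ref{positive}, which we prove again in two complementary cases.

{\it First case: no combination of translates of $u$ with positive coefficients is positive on $\bar B_{b+1}$.} By the Hahn--Banach theorem in $C(\bar B_{b+1})$, there is a probability measure $\mu'$ on this ball with $\int u(y-x)\mu'(dy)\le0$ for all $x$. Its reflection $\mu$ satisfies $u*\mu\le0$. The Fourier transforms of $u$ and $\mu$ are nonzero entire functions, so $u*\mu\ne0$. Therefore $\int u=\int u*\mu<0$, and Lemma \ref{cloud} applies. In the proof of Proposition \ref{positive} we now take $g=\mu*G(\cdot/R)/\int u$. Then $u*g$ is again the convolution of $G(\cdot/R)$ with a fixed compactly supported probability density, and the rest is unchanged.

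{\it Second case: some such combination is positive on $\bar B_{b+1}$.} We may take its coefficients rational, and then integer. Let $\chi\in C_c^\infty(B_{b+1})$ be real and equal to $1$ on $B_b$. Lemma \ref{shell} gives a first family of particles with $W\ge c|\nabla\chi|^2-C\chi^2$. Given $\Lambda$, we adjoin particles with velocity zero so that $q=U+V_x\ge\Lambda$ on $B_{b+1}$, for $x$ in an open set. With $f=(-\Delta+q)\psi$,
\[ \re\int\chi^2\bar\psi f=\int|\nabla(\chi\psi)|^2+\int\big(q\chi^2-|\nabla\chi|^2\big)|\psi|^2 . \]
Hence $\int|\nabla\chi|^2|\psi|^2\ge(\Lambda-1)\|\chi\psi\|^2-\|\chi f\|^2$, and \eqref{pos} follows for large $\Lambda$.
\end{proof}

\section{Comments.}

The proofs use no information on the spectral type of $H_\om$. They apply both in the localized region of \cite{GHK2} and at energies where extended states are expected. The constants, on the other hand, are extremely large, since good points are very rare.

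Our hypotheses on $u$ are stronger than those needed for localization in \cite{GHK2}. We have not treated discontinuous wells, and we have not removed (H2). This hypothesis controls the sign of $W$ on the outermost part of its support, where a solution may be much larger than it is inside. Whether the theorems hold for every bounded well with compact support is left open.

Theorem \ref{ac} uses little of the Poisson law. What matters is that, given the configuration outside a ball, prescribed families of particles may appear in the ball with a density. It is natural to expect the same conclusion for Gibbs processes without hard core. A hard core would forbid the cloud of Lemma \ref{cloud}, and a magnetic field would split the levels of the trap by an amount comparable with the gap. Both cases seem to require a different construction.

\end{document}
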